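\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Excalg}{\Exc_{\mathrm{alg}}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\VV}{\mathbb V}
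\newcommand{\WW}{\mathbb W}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}

\begin{document}

\title{Hyperbolicity of singular spaces modulo special subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We locate the entire curves, and the subvarieties which are not of general type, in singular arithmetic quotients of bounded symmetric domains. For all but finitely many Hilbert modular varieties of a given dimension, they lie in finitely many proper special subvarieties. In prime dimension both exceptional sets are exactly the union of the rational and elliptic Shimura curves. These results follow from a finiteness theorem for monodromy groups, valid for any integral variation of Hodge structure whose period map has discrete fibres.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

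An arithmetic quotient $\Omega/\Gamma$ of a bounded symmetric domain has very strong hyperbolicity properties once $\Gamma$ is replaced by a deep enough subgroup \cite{Nad,Rou,Bru}. The same is true for the base of a variation of Hodge structure \cite{Bru2,Den}. For $\Gamma$ itself, cusps and torsion allow rational curves to appear: every Hilbert modular variety contains the $j$-line. What one expects is described by the conjecture of Green--Griffiths and Lang \cite{GG,Lan}. Write $\Exc$ for the Zariski closure of the union of all non-constant entire curves, and $\Excalg$ for that of all positive-dimensional subvarieties which are not of general type.

\begin{conjecture}\label{conj}
A projective manifold $Y$ of general type satisfies $\Exc(Y)=\Excalg(Y)\neq Y$.
\end{conjecture}

Guo, Hou and Xie \cite{GHX} have just settled the case of surfaces. The conjecture is open in higher dimension.

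Cadorel, Rousseau and Taji \cite{CRT} gave criteria for a singular quotient to have proper exceptional sets (see also \cite{CDG}). Building on \cite{Tsu85,Tsu86,RT}, they verified them for all but finitely many Hilbert modular varieties of each dimension. Their criteria place the exceptional sets in the base locus of a system of modular forms obtained by a dimension count. This base locus is not known, and the equality in Conjecture~\ref{conj} is left open. The purpose of this article is to say where the exceptional sets are.

\begin{definition}
An irreducible variety of positive dimension is \emph{of hyperbolic type} if a smooth projective model of it is of general type, has big cotangent bundle, and has a dense Zariski open subset on which its Kobayashi--Royden pseudometric dominates a hermitian metric.
\end{definition}

This property does not depend on the model, passes to generically finite covers, and excludes Zariski dense entire curves.

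Our general setting is a smooth quasi-projective variety $U$, with a projective compactification $\overline U$, carrying a polarised integral variation of Hodge structure whose period map has discrete fibres. To a subvariety of $U$, or to an entire curve in $\overline U$ meeting $U$, we attach its \emph{monodromy algebra}, the Lie algebra of the Zariski closure over $\Q$ of its monodromy group.

\begin{thma}
There are finitely many smooth irreducible locally closed subvarieties $V_1,\dots,V_r$ of $U$ with the following property. Let $W$ be either a non-constant entire curve in $\overline U$ meeting $U$, or an irreducible subvariety of $U$ of positive dimension which is not of hyperbolic type. Then, for some $j$, $W$ is generically contained in $V_j$ and its monodromy algebra contains a non-zero ideal of the monodromy algebra of $V_j$.
\end{thma}

For example, if the monodromy algebra of $U$ is simple over $\Q$, every Zariski dense entire curve has the same monodromy algebra as $U$.

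Now let $X=\Omega/\Gamma$ be a connected Shimura variety, where $\Gamma$ may have torsion. By an entire curve of $X$ we mean one in the Baily--Borel compactification which meets $X$, and we take exceptional sets inside $X$. We say that $X$, or a special subvariety of $X$, is \emph{hyperbolic modulo special subvarieties} if it has finitely many proper special subvarieties whose union contains all its positive-dimensional subvarieties not of hyperbolic type. This union then contains both exceptional sets. On a resolution of the compactification, one only has to add the boundary and the exceptional locus of the resolution.

A special subvariety has a semisimple Lie algebra over $\Q$, defined up to conjugation by $\Gamma$ (see Section~\ref{quotients}).

\begin{thmb}
For every connected Shimura variety $X$ there is a finite set $\mathcal L$ of $\Gamma$-conjugacy classes of $\Q$-simple Lie algebras such that every special subvariety whose Lie algebra has no factor in $\mathcal L$ is hyperbolic modulo special subvarieties.
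\end{thmb}

We say that $\Omega/\Gamma$ is \emph{of Hodge type and genus $g$} if $\Omega$ is a component of a Shimura datum which embeds in the Siegel datum of genus $g$, the group $H$ of this datum has $\Q$-simple adjoint group, and $\Gamma\subset H^{\mathrm{der}}(\Q)$ is arithmetic. No condition is put on the degree of the polarisation.

\begin{thmc}
Fix $g$. The quotients $\Omega/\Gamma$ of Hodge type and genus $g$ which are not hyperbolic modulo special subvarieties involve only finitely many Lie algebras $\operatorname{Lie}H^{\mathrm{der}}$, up to isomorphism over $\Q$. They are all finite covers of finitely many arithmetic quotients.
\end{thmc}

For Hilbert modular varieties this sharpens \cite[Theorem D]{CRT} as follows. Here $\mathfrak H$ is the upper half plane.

\begin{thmd}
Let $n\geq2$ and let $q$ be the smallest prime factor of $n$. For all but finitely many totally real fields $K$ of degree $n$, and every arithmetic subgroup $\Gamma\subset SL_2(K)$, the variety $X=\mathfrak H^n/\Gamma$ is hyperbolic modulo special subvarieties. Moreover:
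\begin{enumerate}
\item every subvariety of dimension greater than $n/q$ is of hyperbolic type, and $\Exc(X)$ and $\Excalg(X)$ have dimension at most $n/q$;
\item if $n$ is prime, $X$ contains only finitely many Shimura curves of geometric genus at most one, and their union is equal to both $\Exc(X)$ and $\Excalg(X)$.
\end{enumerate}
\end{thmd}

We do not prove Conjecture~\ref{conj} in general, nor for the exceptions in these statements. Our finite lists are not effective, and the method gains nothing from passing to a subgroup of finite index in an exceptional lattice.

\medskip

As in \cite{Nad,CRT}, we multiply a negatively curved metric by the norm of a section vanishing to high order at its poles. The new point is where this section comes from. The monodromy of $W$ is recorded by a flat line in a fixed vector bundle on $U$, so all the $W$ lift to a single algebraic variety. Near a pole of the metric, the lift lies in the fixed locus of a local monodromy. Inside the Zariski closure of the lifts, this analytic set has positive codimension, unless the conclusion of Theorem~A already holds. Vanishing to high order along it then imposes a negligible number of conditions. No volume formula and no count of elliptic points is needed.

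This count is the one in the Schneider--Lang method, in the geometric form of Bost \cite{Bos} and Gasbarri \cite{Gas}. Its use at degenerate fibres recalls the method of G-functions \cite{And89}. The form of Theorem~A, and the Noetherian induction in a flat bundle, are modelled on the geometric Zilber--Pink theorems \cite{BKU,BU}. The passage from the metric to positivity follows \cite{BC,BD,VZ}. For algebraic curves, the closest earlier results that we know are those of Bakker and Tsimerman on the geometric Frey--Mazur and torsion conjectures \cite{BT16,BT18}, which rest on volume estimates.

Section~\ref{hodge} collects the tools. Theorem~A is proved in Section~\ref{monodromy}, Theorems~B and~C in Section~\ref{quotients}, and Theorem~D in Section~\ref{hilbert}.

\section{Variations of Hodge structure}\label{hodge}

\subsection{Preliminaries on Hodge metrics}

We write $dd^c=i\partial\bar\partial$, and a \emph{variation} is a polarised variation of integral Hodge structure. Two general results will be used.

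The Ahlfors--Schwarz lemma \cite[\S3]{Dem} says that if $\mu=e^\chi\, i\,dt\wedge d\bar t$ on the unit disc $\D$, with $\chi$ subharmonic and $dd^c\chi\geq c\mu$ for some $c>0$, then $e^\chi\leq 2c^{-1}(1-|t|^2)^{-2}$.

Boucksom's theorem \cite{Bou} says that if a line bundle on a projective manifold of dimension $p$ has a singular metric with curvature current $\Theta\geq0$, then its volume is at least $\int(\Theta_{ac}/2\pi)^p$. In particular it is big if $\Theta$ dominates a positive form on some open set.

Let $\VV$ be a variation on a complex manifold, and $(E,\theta)$ its Higgs bundle with the Hodge metric. The flat connection is the sum of the Chern connection and of $\theta+\theta^*$. The \emph{Hodge form} is the semipositive $(1,1)$-form
\[
\omega(\xi)=\tr(\theta_\xi\theta_\xi^*).
\]
It is compatible with pull-backs, which we often omit from the notation. The Hodge form of a tensor construction on $\VV$ is at most a constant times $\omega$. The following are standard consequences of Griffiths' curvature formula \cite{GS,Zuo}.

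\begin{itemize}
\item[(H1)] If $e$ is a local holomorphic section of $E$ with $\theta e=0$, then $\log|e|^2$ is plurisubharmonic.
\item[(H2)] The line bundle $L=\bigotimes_j\det F^j$, built from the Hodge filtration, has curvature $\omega$.
\item[(H3)] There is $\gamma>0$, depending only on the rank of $\VV$, such that on a base of dimension $p$ one has $dd^c\log\omega^p\geq\gamma\omega$ wherever $\omega$ is positive definite. Indeed, $\omega$ has non-positive bisectional curvature and holomorphic sectional curvature at most $-\gamma$.
\end{itemize}

\begin{lemma}\label{flat}
A non-zero local flat section $v$ of $\VV_\C$ satisfies $dd^c\log|v|^2\leq4\omega$.
\end{lemma}

\begin{proof}
Restrict to a disc with coordinate $t$. The covariant derivatives of $v$ for the Chern connection are $-\theta v$ and $-\theta^*v$. Hence $\partial_t|v|^2=-2\langle\theta v,v\rangle$. Since $\theta$ is holomorphic,
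\[
\partial_{\bar t}\partial_t|v|^2=2|\theta v|^2+2|\theta^*v|^2\leq4\tr(\theta\theta^*)\,|v|^2 .
\]
Finally, $dd^c\log|v|^2\leq|v|^{-2}dd^c|v|^2$.
\end{proof}

Suppose now that the base $V$ is smooth, irreducible and quasi-projective. Its monodromy algebra $\fh_V$ is a local subsystem of $\End(\VV_\Q)$.

\begin{itemize}
\item[(H4)] The algebra $\fh_V$ is semisimple, it is a subvariation of $\End(\VV_\Q)$, and $\theta$ takes values in $\fh_V\otimes\C$.
\end{itemize}

For semisimplicity see \cite{And92}. The rest follows from the theorem of the fixed part \cite{Sch}: $\fh_V$ is the annihilator of the tensors fixed by the connected monodromy group, and these form constant subvariations on a finite cover.

\begin{lemma}\label{growth}
Let $f:\D^*\times\D^{p-1}\to V$ be holomorphic, with $t$ the coordinate on $\D^*$. Then $|t|^2f^*\omega$ is bounded near the origin. If the monodromy of $f$ acts trivially on $\fh_V$, then $f^*\omega$ is bounded near the origin.
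\end{lemma}

\begin{proof}
The first assertion follows from (H3) and the Ahlfors--Schwarz lemma, applied on the universal cover in each coordinate direction.

In the second case the variation $f^*\fh_V$ has trivial monodromy, so it extends to $\D^p$ \cite[\S4]{Sch}. Its Hodge form is therefore bounded near the origin. This form is $\kappa(\theta,\theta^*)$, with $\kappa$ the Killing form of $\fh_V$. On each simple ideal of $\fh_V\otimes\C$, the form $\kappa$ is a fixed positive multiple of the trace form of $\VV$, and these ideals are stable under adjoints. So $\kappa(\theta,\theta^*)$ and $\omega$ are comparable.
\end{proof}

Let $\overline V$ be a smooth projective compactification whose boundary $D$ has simple normal crossings.

\begin{lemma}\label{psi}
Assume that the period map of $V$ is generically immersive, and let $\eta$ be a smooth real $(1,1)$-form on $\overline V$. There are $c>0$ and a smooth function $\psi\leq0$ on a dense Zariski open subset of $V$ such that $dd^c\psi\geq\eta-c\omega$.
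\end{lemma}

\begin{proof}
Choose a hermitian line bundle $A$ on $\overline V$ with curvature at least $\eta$. Let $V'\to V$ be the Galois cover trivialising $\VV/3\VV$. Take a smooth projective compactification of $V'$ over $\overline V$, with normal crossing boundary $D'$. The local monodromies are now unipotent, so the Hodge metric has logarithmic growth on the canonical extension of $L$ \cite{Sch,CKS}. By (H2) it extends to a semipositive singular metric, and $L$ is big.

For some $c$ there is thus a non-zero section $\sigma$ of $L^c\otimes A^{-1}$ vanishing on $D'$. Its norm is bounded, say by $1$. Take for $\psi$ the average of $\log|\sigma|^2$ over the Galois group.
\end{proof}

\subsection{Flat lines}

Let $U$ and $\VV$ be as in Theorem~A. A \emph{test map} $\varphi:Y\dashrightarrow\overline U$ is either a non-constant entire curve meeting $U$, with $Y=\C$, or a birational map from a projective manifold $Y$ to a positive-dimensional subvariety of $U$. We denote by $\Delta_\varphi$ its monodromy group and by $\fh_\varphi$ its monodromy algebra. They are computed on the open set where $\varphi$ is holomorphic with values in $U$, and are unchanged if a proper analytic subset is removed from it.

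Put
\[
\EE=\End(\VV_\Q)\oplus\End(\VV_\Q)^{\otimes2},\qquad e=\operatorname{rank}\EE,\qquad \WW=\bigoplus_{d}\ \bigwedge\nolimits^d(\EE^{\oplus e}).
\]
These are variations of weight zero, independent of $\varphi$.

\begin{lemma}\label{line}
For each test map there is a local subsystem $\ell_\varphi\subset\varphi^*\WW$ of rank one with the following property at every point $y$. Any automorphism of $\VV_{\varphi(y)}$ which preserves $\ell_{\varphi,y}$ preserves every $\Delta_\varphi$-stable subspace of $\EE_{\varphi(y)}$.
\end{lemma}

\begin{proof}
By parallel transport it suffices to work at one point. Let $\mathcal A\subset\End(\EE_{\varphi(y)})$ be the $\Q$-span of $\Delta_\varphi$. A basis identifies $\End(\EE_{\varphi(y)})$, with the action by left multiplication, with $\EE_{\varphi(y)}^{\oplus e}$. The top exterior power of $\mathcal A$ is then a $\Delta_\varphi$-stable line in $\WW_{\varphi(y)}$. If $g$ preserves this line, then $g\mathcal A=\mathcal A$. Since $1\in\mathcal A$, the action of $g$ is a linear combination of elements of $\Delta_\varphi$.
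\end{proof}

Give $\WW\otimes\mathcal O_U$ its algebraic structure with regular singularities \cite{Del70}, and let $\pi:P\to U$ be its bundle of lines. The line $\ell_\varphi$ defines a lift $\widetilde\varphi$ of $\varphi$ to $P$.

\subsection{Auxiliary sections}

\begin{lemma}\label{count}
Let $\overline Z$ be an irreducible projective variety of dimension $d$, with an ample line bundle $B$. Consider finitely many reduced closed analytic subsets $F_a$ of open subsets of $\overline Z$, all of dimension less than $d$. Let $\mathcal I_a\subset\mathcal O_{F_a}$ be the ideal of a compact analytic subset $E_a\subset F_a$. For every integer $M\geq1$ and all large $m$, there is a non-zero $s\in H^0(\overline Z,B^m)$ whose restriction to each $F_a$ is a section of $\mathcal I_a^{Mm}\otimes B^m$.
\end{lemma}

\begin{proof}
Fix $a$ and drop it from the notation. The number of linear conditions is at most
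\[
\sum_{j<Mm}h^0\bigl(E,(\mathcal I^j/\mathcal I^{j+1})\otimes B^m\bigr).
\]
The set $E$ is projective by Chow's theorem. The exceptional divisor $E'$ of the blow-up of $\mathcal I$ is projective over $E$, of dimension at most $d-2$. For $j\geq j_0$ the sheaf $\mathcal I^j/\mathcal I^{j+1}$ is the direct image of $\mathcal O_{E'}(j)$, so the corresponding term is $O((m+j)^{d-2})$. Each of the first $j_0$ terms is $O(m^{d-1})$. For fixed $M$ the sum is thus $O(m^{d-1})$, whereas $h^0(\overline Z,B^m)$ grows like $m^d$.
\end{proof}

\section{Hyperbolicity and monodromy}\label{monodromy}

In this section we prove Theorem~A. To each subvariety of $P$ we attach a group $N$. When $N$ is infinite it provides the required ideal, and when $N$ is finite we construct a singular metric.

\subsection{Singular metrics}

Let $Z\subset P$ be closed and irreducible, with $\dim\pi(Z)>0$. Let $V$ be the smooth locus of the Zariski closure of $\pi(Z)$, and $Z^\circ$ the smooth locus of $Z\cap\pi^{-1}(V)$. Choose a smooth projective compactification $\overline V$ with simple normal crossing boundary $D=\sum D_i$. Let $\mathcal H$ be Deligne's logarithmic extension of $\WW\otimes\mathcal O_V$ to $\overline V$, and $\overline Z$ the closure of $Z^\circ$ in the bundle of lines of $\mathcal H$. We keep the letter $\pi$ for the projection to $\overline V$.

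Fix a base point $z\in Z^\circ$ and let $\Pi$ be the monodromy group of $\pi^*\VV$ on $Z^\circ$. Since $Z^\circ\to V$ is dominant, $\Pi$ has finite index in the monodromy group of $V$. Transporting the tautological line to the base point gives a holomorphic equivariant map
\[
\delta:\widetilde{Z^\circ}\longrightarrow\mathbb P(\WW_{\pi(z)}\otimes\C)
\]
on the universal cover of $Z^\circ$. We set
\[
N=\{g\in\Pi:\ g\text{ fixes every point of the image of }\delta\}.
\]
This is a normal subgroup of $\Pi$, compatible with changes of base point.

\begin{lemma}\label{infinite}
Assume that $N$ is infinite. If $\widetilde\varphi$ takes values in $Z$ and meets $Z^\circ$, then $\fh_\varphi$ contains a non-zero ideal of $\fh_V$.
\end{lemma}

\begin{proof}
Take $z=\widetilde\varphi(y)$, so that $\Delta_\varphi\subset\Pi$. The Lie algebra $\fn$ of the Zariski closure of $N$ is a non-zero ideal of $\fh_V$, stable under $\Pi$. It is semisimple by (H4). The group $N$ preserves $\ell_{\varphi,y}$, hence every $\Delta_\varphi$-stable subspace of $\EE_{\varphi(y)}$. In particular it preserves $\fh_\varphi$, and so
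\[
[\fn,\fh_\varphi]\subset\fn\cap\fh_\varphi .
\]
Thus $\fn\cap\fh_\varphi$ is an ideal of $\fn$, hence of $\fh_V$.

Suppose that this ideal is zero. Then $\fh_\varphi$ centralises $\fn$, so $\Delta_\varphi$ acts on $\fn$ through a finite group. It therefore fixes a positive definite symmetric tensor in $\fn\otimes\fn$. The line spanned by this tensor is preserved by $N$. As $N$ also preserves a lattice in $\fn$, it acts on $\fn$ through a finite group. Then $\fn$ is abelian, a contradiction.
\end{proof}

Call a meromorphic map $h:Y\dashrightarrow\overline Z$ from a connected complex manifold \emph{flat} if it meets $Z^\circ$ and, over $V$, the pull-back of the tautological line is preserved by the flat connection.

A lift $\widetilde\varphi$ with values in $Z$ which meets $Z^\circ$ is a flat map. Indeed, $\varphi$ is meromorphic as a map to $\overline V$. In codimension one, a flat generator of $\ell_\varphi$ has moderate growth because the connection on $\varphi^*\mathcal H$ is logarithmic. So $\widetilde\varphi$ is meromorphic in codimension one, and then everywhere by Levi's theorem.

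The next statement is the main step of the article.

\begin{proposition}\label{metric}
Assume that $N$ is finite and let $\varepsilon>0$. There are a dense Zariski open subset $Z^1\subset Z^\circ$ and a smooth function $u\leq0$ on $Z^1$ such that, for every flat map $h:Y\dashrightarrow\overline Z$ meeting $Z^1$,
\begin{enumerate}
\item $dd^c(u\circ h)\geq-\varepsilon\,h^*\omega$ on $h^{-1}(Z^1)$;
\item the form $h^*(e^u\omega)$ is locally bounded on $Y$ outside an analytic subset of codimension at least two.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the constants.} Choose a hermitian line bundle $A$ on $\overline V$ such that $B=\mathcal O(1)\otimes\pi^*A$ is ample on $\overline Z$. Fix a smooth metric $|\cdot|_0$ on $\mathcal H$, and a smooth metric on $\mathcal O(D)$ for which the canonical section satisfies $\|s_D\|\leq1$. The Hodge metric $|\cdot|$ has moderate growth \cite{Sch,CKS}. After scaling $|\cdot|_0$, there is therefore $k$ with
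\begin{equation}\label{moderate}
|v|_0^2\leq\|s_D\|^{-2k}|v|^2\qquad(v\in\mathcal H|_V).
\end{equation}
The period map of $V$ has discrete fibres, so Lemma~\ref{psi} applies. Take for $\eta$ the curvature of $A\otimes\mathcal O((k+1)D)$, and let $\psi$ be the resulting function.

Let $s\in H^0(\overline Z,B^m)$ be non-zero, with norm $\|s\|\leq1$ for the smooth metrics. At a point of $Z^\circ$ represented by a vector $v$, the value $s\cdot v^m$ lies in $A^m$. Put
\[
u_s=\frac1m\log|s\cdot v^m|_A^2-\log|v|^2+(k+1)\log\|s_D\|^2+\psi .
\]
This function does not depend on the choice of $v$, and is smooth on a dense Zariski open subset $Z^1$ of $Z^\circ$. By \eqref{moderate},
\begin{equation}\label{upper}
u_s\leq\frac1m\log\|s\|^2+\log\|s_D\|^2\leq0 .
\end{equation}
Along a flat map $h$ we may locally choose $v$ flat. Then $s\cdot v^m$ is holomorphic, and Lemma~\ref{flat} for $\WW$, together with Lemma~\ref{psi}, gives
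\begin{equation}\label{lower}
dd^c(u_s\circ h)\geq-C\,h^*\omega .
\end{equation}
The constant $C>0$ is independent of $m$, $s$ and $h$. Fix an integer $M\geq C/\varepsilon$.

\smallskip
\emph{Step 2: the section.} In a chart adapted to $D$ the local fundamental group is abelian, so the monodromy around $D_i$ is an automorphism of the local system. These automorphisms glue to an automorphism $T_i$ on a neighbourhood of $D_i$, with $D$ removed. By functoriality of Deligne's extension, $T_i$ extends to a holomorphic automorphism of $\mathcal H$ near $D_i$.

For a non-zero multi-index $a=(a_i)$ of non-negative integers, put $D_a=\bigcap_{a_i>0}D_i$. The automorphism $T_a=\prod T_i^{a_i}$ is defined near $D_a$. The points of $\overline Z$ which it fixes form a closed analytic subset of a neighbourhood of $\pi^{-1}(D_a)$. Let $F_a$ be the union of its irreducible components of dimension less than $\dim Z$. The set $E_a=F_a\cap\pi^{-1}(D_a)$ is compact.

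Apply Lemma~\ref{count} to the finitely many $a$ with $\sum a_i<M$. This gives a section $s$, and we set $u=u_s/M$. Assertion (1) follows from \eqref{lower}.

\smallskip
\emph{Step 3: boundedness.} Outside a subset of codimension two, it suffices to consider a polydisc in $Y$ on which $h$ is holomorphic and sends the complement of $\{t=0\}$ to $Z^1$. Let $a_i$ be the order of $(\pi h)^*D_i$ along $t=0$. If $a=0$, then $\pi h$ takes values in $V$, and $h^*\omega$ is locally bounded. Otherwise $\pi h$ sends $\{t=0\}$ to $D_a$, and the monodromy around $t=0$ is $T_a$. If $T_a$ acts trivially on $\fh_V$, then $h^*\omega$ is locally bounded by Lemma~\ref{growth}. In both cases we conclude because $u\leq0$.

Suppose that $T_a$ acts non-trivially on $\fh_V$. We claim that
\begin{equation}\label{zero}
u\circ h\leq\log|t|^2+O(1).
\end{equation}
By Lemma~\ref{growth} this will finish the proof. If $\sum a_i\geq M$, the claim follows from the term $\log\|s_D\|^2$ in \eqref{upper}.

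Assume $\sum a_i<M$. The pull-back of the tautological line is flat and single-valued, so it is preserved by $T_a$. After shrinking the polydisc, its image lies in an irreducible component of the fixed locus of $T_a$. Choose the base point $z\in Z^\circ$ in this image. Then $T_a\in\Pi$, since the loop around $t=0$ is mapped to $Z^\circ$.

If the component had dimension $\dim Z$, it would contain a neighbourhood of the smooth point $z$. Then $T_a$ would fix the values of $\delta$ on an open set, hence everywhere, so that $T_a\in N$. But $N$ is finite and normal in $\Pi$. It is therefore centralised by the identity component of the Zariski closure of $\Pi$, and acts trivially on $\fh_V$. This contradicts our assumption on $T_a$.

Hence $h$ takes values in $F_a$, and sends $\{t=0\}$ to $E_a$. By the choice of $s$, the section $h^*s$ is divisible by $t^{Mm}$. Now \eqref{zero} follows from \eqref{upper}.
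\end{proof}

\subsection{Proofs}

Let $\VV'=\bigotimes_j\bigwedge^{\operatorname{rank}F^j}\VV$, with Higgs field $\theta'$. The smallest non-zero step of its Hodge filtration is the line bundle $L$ of (H2). Let $k_0$ be the length of this filtration, and fix
\[
\varepsilon=\min\Bigl(\frac{\gamma}{2\dim U},\frac1{4k_0}\Bigr).
\]

\begin{lemma}\label{finite}
Assume that $N$ is finite, and let $Z^1$ be given by Proposition~\ref{metric}. If $\varphi:Y\dashrightarrow\overline U$ is a test map whose lift takes values in $Z$ and meets $Z^1$, then $Y$ is projective and of hyperbolic type.
\end{lemma}

\begin{proof}
First let $h:\D\to\overline Z$ be a flat disc meeting $Z^1$, with $h^*\omega\not\equiv0$. On $h^{-1}(Z^1)$, the pseudometric $\mu=h^*(e^u\omega)$ satisfies
\[
dd^c\log\mu\geq(\gamma-\varepsilon)\,h^*\omega\geq\frac\gamma2\,\mu ,
\]
by (H3) and because $u\leq0$. It is locally bounded on $\D$. So $\log\mu$ extends to a subharmonic function, and the inequality holds on $\D$ in the sense of currents. By the Ahlfors--Schwarz lemma, the density of $\mu$ at the origin is at most $4/\gamma$.

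Apply this to the discs in $Y$, composed with $\widetilde\varphi$. We find that the Kobayashi--Royden pseudometric of $Y$ dominates a multiple of $e^u\omega$ on $\widetilde\varphi^{-1}(Z^1)$. The latter form is generically positive definite, as the period map has discrete fibres. This excludes $Y=\C$, and proves the metric condition when $Y$ is projective.

Let $Y$ be projective of dimension $p$. On a dense Zariski open set,
\[
dd^c\log(e^u\omega)^p\geq(\gamma-p\varepsilon)\,\omega\geq\frac\gamma2\,\omega .
\]
The local weights $\log(e^u\omega)^p$ are locally bounded above in codimension one. They extend to plurisubharmonic functions there, and then across the remaining set of codimension two. They define a semipositive singular metric on $K_Y$, and Boucksom's theorem gives
\begin{equation}\label{volume}
\vol(K_Y)\geq\Bigl(\frac\gamma{4\pi}\Bigr)^p\int_Y\omega^p>0 .
\end{equation}

It remains to treat the cotangent bundle. Let $k$ be the largest integer such that $(\theta')^k$ does not vanish identically on $L$ over $Y$. We have $k\leq k_0$, and $k\geq1$ by (H1) and (H2). For a local generator $l$ of $L$ and a tangent vector $\xi$, put
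\[
\chi(\xi)=u+\frac12\log\omega(\xi)+\frac1{2k}\log\frac{|(\theta'_\xi)^k\,l|^2}{|l|^2}.
\]
On the total space of the tangent bundle, $\theta_\xi$ and $(\theta'_\xi)^kl$ are holomorphic sections of the Higgs bundles of $\End\VV$ and $\VV'$. Both are killed by the Higgs field: the first because $\theta\wedge\theta=0$, the second by the choice of $k$. By (H1), $\log\omega(\xi)$ is plurisubharmonic, and with (H2) we obtain
\[
dd^c\chi\geq\frac12\,dd^c\log\omega(\xi)+\frac1{4k}\,\omega .
\]
The right-hand side is generically positive on the bundle of lines of $T_Y$, because its first term is positive on the fibres. Moreover $e^{\chi(\xi)}$ is at most a constant times $e^u\omega(\xi)$. So $\chi$ extends as above to a semipositive singular metric on the dual of the tautological bundle. By Boucksom's theorem this bundle is big, that is, $\Omega_Y$ is big.
\end{proof}

\begin{proof}[Proof of Theorem A]
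For each $Z$ as above we have defined $V$ and, when $N$ is finite, a dense open subset $Z^1$. When $N$ is infinite put $Z^1=Z^\circ$. Start from $Z=P$, pass to the irreducible components of $Z\setminus Z^1$, and repeat, discarding the components which lie in a fibre of $\pi$. This gives finitely many subvarieties $Z$. Let $V_1,\dots,V_r$ be the corresponding varieties $V$.

The Zariski closure of the lift of a test map $\varphi$ is irreducible and does not lie in a fibre of $\pi$. So the lift takes values in one of these $Z$ and meets $Z^1$. If $\varphi$ is an entire curve, or parametrises a subvariety which is not of hyperbolic type, then $N$ is infinite by Lemma~\ref{finite}. Lemma~\ref{infinite} gives the conclusion.
\end{proof}

\begin{remark}
Every subvariety which does not satisfy the conclusion of Theorem~A obeys \eqref{volume}, with a constant depending only on its dimension and on the rank of $\VV$. For curves this is a uniform linear bound for the Hodge degree in terms of the genus.
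\end{remark}

\section{Quotients of bounded symmetric domains}\label{quotients}

\subsection{Special subvarieties}

Let $(G,\Omega)$ be a connected Shimura datum, with $G$ adjoint and Lie algebra $\fg$. Let $\Gamma\subset G(\Q)$ be an arithmetic group preserving $\Omega$, and $X=\Omega/\Gamma$. We refer to \cite{Moo} for the following notions.

A \emph{special subdomain} is an orbit $\Omega'=M_x(\R)^+\cdot x$, where $M_x\subset G$ is the Mumford--Tate group of a point $x\in\Omega$. Its \emph{Lie algebra} $\fg(\Omega')$ is that of $M_x^{\mathrm{der}}$, and its image in $X$ is a \emph{special subvariety}. A non-empty intersection of special subdomains is special, and $\Omega'\subset\Omega''$ implies $\fg(\Omega')\subset\fg(\Omega'')$.

A \emph{lift} of an irreducible subvariety $W\subset X$ is an irreducible analytic component $\widetilde W$ of its preimage in $\Omega$. Let $\fh(\widetilde W)\subset\fg$ be the Lie algebra of the Zariski closure of its stabiliser in $\Gamma$. By the theorem of Deligne and Andr\'e \cite{And92}, $\fh(\widetilde W)$ is an ideal in the Lie algebra of the smallest special subdomain containing $\widetilde W$.

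\begin{proposition}\label{domains}
There are finitely many special subdomains $\Omega_1,\dots,\Omega_r$ with the following property. If $W\subset X$ is irreducible, of positive dimension and not of hyperbolic type, then some lift $\widetilde W$ lies in some $\Omega_j$, and $\fh(\widetilde W)$ contains a simple ideal of $\fg(\Omega_j)$.
\end{proposition}

\begin{proof}
The variety $X$ is the quotient of a smooth variety by a finite group. It is thus a finite union of smooth irreducible locally closed strata $U$ along which the isotropy is constant. A component $\widetilde U$ of the preimage of $U$ is open in the fixed locus $\Omega^F$ of the common stabiliser $F$ of its points. If $\Gamma_U$ is the stabiliser of $\widetilde U$, then $\widetilde U\to U$ is an unramified covering with group $\Gamma_U/F$.

This group acts on the invariant subalgebra $\fg^F$, which is a Hodge substructure of $\fg$ at every point of $\Omega^F$. We obtain a variation of weight zero on $U$. Its Higgs field is the adjoint action of $T_x\Omega^F=(\fg^F)^{-1,1}$. This action is faithful, since $\fg^F\otimes\C$ contains the element defining the Hodge grading. So the period map is immersive, and Theorem~A applies to each stratum.

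For each of the finitely many subvarieties $V$ so obtained, choose a lift $\widetilde V$ of its closure and take the smallest special subdomain containing it. These are the $\Omega_j$. The algebra $\fh(\widetilde V)$ is a semisimple subalgebra of $\fg^F$, so it acts faithfully on $\fg^F$. It is therefore identified with the monodromy algebra of $V$, and likewise for subvarieties of $V$.

Now $W$ is generically contained in one stratum. By Theorem~A it has a lift in some $\widetilde V$ such that $\fh(\widetilde W)$ contains a non-zero ideal of $\fh(\widetilde V)$. This is an ideal of the corresponding $\fg(\Omega_j)$.
\end{proof}

\subsection{Proofs of Theorems B and C}

\begin{proof}[Proof of Theorem B]
Let $\mathcal L$ be the set of conjugacy classes of the simple ideals of the $\fg(\Omega_j)$. Let $S$ be the image of a special subdomain $\Omega_S$ whose Lie algebra has no factor in $\mathcal L$. Let $W\subset S$ be of positive dimension and not of hyperbolic type, and choose a lift $\widetilde W\subset\Omega_S$. By Proposition~\ref{domains}, there are $j$, $g\in\Gamma$ and a simple ideal $\fn$ of $\fg(g\Omega_j)$ with
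\[
\widetilde W\subset\Omega_S\cap g\Omega_j,\qquad\fn\subset\fh(\widetilde W)\subset\fg(\Omega_S).
\]
If $\Omega_S\subset g\Omega_j$, then $\fn$ is an ideal of $\fg(\Omega_S)$, contrary to the hypothesis. So $\Omega_S\cap g\Omega_j$ is a proper special subdomain of $\Omega_S$.

It remains to see that these intersections have finitely many images in $X$. Take a torsion-free subgroup $\Gamma'\subset\Gamma$ of finite index. The $g\Omega_j$ form finitely many $\Gamma'$-orbits. For a representative $\Omega'$ of such an orbit, divide $\Omega_S$ and $\Omega'$ by their stabilisers in $\Gamma'$, and form the fibre product over $\Omega/\Gamma'$. This is an algebraic variety, so it has finitely many connected components. These components are the quotients of the non-empty intersections $\Omega_S\cap g\Omega'$ with $g\in\Gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The group $\Gamma$ preserves a lattice $\Lambda$ of rank $2g$ on which the symplectic form is integral. We remove the discriminant by Zarhin's trick \cite{Zar}. Choose $b\geq1$ with $b\Lambda^\vee\subset\Lambda$. By the four squares theorem there is $\alpha\in M_4(\Z)$ with ${}^t\alpha\,\alpha=(b-1)I$. The lattice
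\[
\Lambda'=\{(x,y)\in(\Lambda^\vee)^4\oplus(\Lambda^\vee)^4:\ y\equiv\alpha x\bmod\Lambda^4\}
\]
is integral and $\Gamma$-stable. It contains $\Lambda^8$ with index $[\Lambda^\vee:\Lambda]^4$, so it is unimodular.

The diagonal embedding thus induces a finite morphism from $\Omega/\Gamma$ onto a special subvariety $S$ of the moduli space $\mathcal A_{8g}$ of principally polarised abelian varieties. The Lie algebra of $S$ is $\fn=\operatorname{Lie}H^{\mathrm{der}}$. Let $\mathcal L$ be the set given by Theorem~B for $\mathcal A_{8g}$.

If $\fn\notin\mathcal L$, then $S$ is hyperbolic modulo special subvarieties. So is $\Omega/\Gamma$, because hyperbolic type passes to finite covers and the preimage of a special subvariety is a finite union of special subvarieties.

If $\fn\in\mathcal L$, there are finitely many possibilities for $\fn$ together with its lattice $\fn\cap\End(\Lambda')$, and for the invariant complex structure on its symmetric space $\Omega$. The automorphisms of $\fn$ preserving these data form an arithmetic group which contains the image of $\Gamma$. This gives the finitely many quotients in the statement.
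\end{proof}

\section{Hilbert modular varieties}\label{hilbert}

Let $K$ be a totally real field of degree $n$. We first recall why special subvarieties are small in this setting.

\begin{lemma}\label{goursat}
Let $\fg$ be a $K$-form of $\mathfrak{sl}_2$, viewed as a Lie algebra over $\Q$. If $\fh\subset\fg$ is a non-zero semisimple subalgebra, then $\fh\otimes\C\simeq\mathfrak{sl}_2(\C)^d$ for a divisor $d$ of $n$. One has $d=n$ only if $\fh=\fg$.
\end{lemma}

\begin{proof}
We have $\fg\otimes\C=\bigoplus_\sigma\mathfrak{sl}_2(\C)$, where $\sigma$ runs over the embeddings of $K$. Each projection is injective on $\fh$. Its restriction to $\fh\otimes\C$ is therefore surjective, and factors through exactly one simple factor. Every simple factor occurs in this way. This defines a Galois equivariant surjection from the embeddings of $K$ to the simple factors. The Galois group is transitive on the embeddings, so all fibres have the same cardinality. The last assertion follows by comparing dimensions.
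\end{proof}

\begin{proof}[Proof of Theorem D]
The group of matrices in $GL_2(K)$ with rational determinant acts on $K^2$ by similitudes of the symplectic form $\tr_{K/\Q}\circ\det$. So $X$ is of Hodge type and genus $n$. Its Lie algebra $\mathfrak{sl}_2(K)$ determines $K$, as the commutant of the adjoint representation. By Theorem~C, $X$ is hyperbolic modulo special subvarieties unless $K$ belongs to a finite set.

By Lemma~\ref{goursat}, a proper special subvariety has dimension at most $n/q$. The Zariski closure of an entire curve is not of hyperbolic type, and (1) follows.

If $n$ is prime, every positive-dimensional subvariety which is not of hyperbolic type is one of finitely many Shimura curves. For a curve, not being of general type and carrying an entire curve are both equivalent to having geometric genus at most one. This proves (2).
\end{proof}

\begin{remark}
The degree has to be fixed. The modular embeddings of the Hecke triangle groups \cite{CW} give rational curves, contained in no proper special subvariety, on Hilbert modular varieties of unbounded dimension.
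\end{remark}

Finally, the same argument gives compact quotients, with torsion allowed, whose exceptional sets are empty.

\begin{corollary}
Let $n$ be prime. Consider the quaternion algebras $B$ over totally real fields of degree $n$ which are split at some real place and ramified at another. For all but finitely many such $B$, and every arithmetic group $\Gamma$ of elements of reduced norm one, the compact quotient of the polydisc by $\Gamma$ is Kobayashi hyperbolic. All its positive-dimensional subvarieties are of hyperbolic type.
\end{corollary}

\begin{proof}
After tensoring $B$ with a CM quadratic extension of its centre, one sees that the quotient is of Hodge type and genus $4n$ \cite[\S6]{Del71}. Its Lie algebra determines $B$, so Theorem~C applies with finitely many exceptions.

By Lemma~\ref{goursat}, the Lie algebra $\fh$ of a proper special subvariety of positive dimension would be a $\Q$-form of $\mathfrak{sl}_2$. Then $\fh\otimes\R$ would project isomorphically onto both a compact and a split real factor, which is impossible. So all positive-dimensional subvarieties are of hyperbolic type, and there is no entire curve. Brody's theorem for compact complex spaces gives Kobayashi hyperbolicity.
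\end{proof}

\begin{thebibliography}{And92}

\bibitem[And89]{And89} Y. Andr\'e, \emph{G-functions and geometry}, Vieweg, 1989.

\bibitem[And92]{And92} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).

\bibitem[BT16]{BT16} B. Bakker and J. Tsimerman, $p$-torsion monodromy representations of elliptic curves over geometric function fields, \emph{Ann. of Math.} 184 (2016).

\bibitem[BT18]{BT18} B. Bakker and J. Tsimerman, The geometric torsion conjecture for abelian varieties with real multiplication, \emph{J. Differential Geom.} 109 (2018).

\bibitem[BKU24]{BKU} G. Baldi, B. Klingler and E. Ullmo, On the distribution of the Hodge locus, \emph{Invent. Math.} 235 (2024).

\bibitem[BU24]{BU} G. Baldi and D. Urbanik, Effective atypical intersections and applications to orbit closures, preprint, 2024.

\bibitem[Bos01]{Bos} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, \emph{Publ. Math. IH\'ES} 93 (2001).

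\bibitem[Bou02]{Bou} S. Boucksom, On the volume of a line bundle, \emph{Internat. J. Math.} 13 (2002).

\bibitem[BD21]{BD} S. Boucksom and S. Diverio, A note on Lang's conjecture for quotients of bounded domains, \emph{\'Epijournal G\'eom. Alg\'ebrique} 5 (2021).

\bibitem[Bru20a]{Bru} Y. Brunebarbe, A strong hyperbolicity property of locally symmetric varieties, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem[Bru20b]{Bru2} Y. Brunebarbe, Increasing hyperbolicity of varieties supporting a variation of Hodge structures with level structures, preprint, 2020.

\bibitem[BC20]{BC} Y. Brunebarbe and B. Cadorel, Hyperbolicity of varieties supporting a variation of Hodge structure, \emph{Int. Math. Res. Not.} (2020).

\bibitem[CDG22]{CDG} B. Cadorel, S. Diverio and H. Guenancia, On subvarieties of singular quotients of bounded domains, \emph{J. Lond. Math. Soc.} 106 (2022).

\bibitem[CRT19]{CRT} B. Cadorel, E. Rousseau and B. Taji, Hyperbolicity of singular spaces, \emph{J. \'Ec. polytech. Math.} 6 (2019).

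\bibitem[CKS86]{CKS} E. Cattani, A. Kaplan and W. Schmid, Degeneration of Hodge structures, \emph{Ann. of Math.} 123 (1986).

\bibitem[CW90]{CW} P. Cohen and J. Wolfart, Modular embeddings for some non-arithmetic Fuchsian groups, \emph{Acta Arith.} 56 (1990).

\bibitem[Del70]{Del70} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem[Del71]{Del71} P. Deligne, Travaux de Shimura, \emph{S\'eminaire Bourbaki}, expos\'e 389, 1971.

\bibitem[Dem97]{Dem} J.-P. Demailly, Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials, \emph{Proc. Sympos. Pure Math.} 62, Part 2 (1997).

\bibitem[Den23]{Den} Y. Deng, Big Picard theorems and algebraic hyperbolicity for varieties admitting a variation of Hodge structures, \emph{\'Epijournal G\'eom. Alg\'ebrique} 7 (2023).

\bibitem[Gas10]{Gas} C. Gasbarri, Analytic subvarieties with many rational points, \emph{Math. Ann.} 346 (2010).

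\bibitem[GG80]{GG} M. Green and P. Griffiths, Two applications of algebraic geometry to entire holomorphic mappings, in \emph{The Chern Symposium 1979}, Springer, 1980.

\bibitem[GS69]{GS} P. Griffiths and W. Schmid, Locally homogeneous complex manifolds, \emph{Acta Math.} 123 (1969).

\bibitem[GHX26]{GHX} B. Guo, L. Hou and S.-Y. Xie, Entire curves on surfaces of log general type, arXiv:2612.24584.

\bibitem[Lan86]{Lan} S. Lang, Hyperbolic and Diophantine analysis, \emph{Bull. Amer. Math. Soc.} 14 (1986).

\bibitem[Moo98]{Moo} B. Moonen, Linearity properties of Shimura varieties I, \emph{J. Algebraic Geom.} 7 (1998).

\bibitem[Nad89]{Nad} A. Nadel, The nonexistence of certain level structures on abelian varieties over complex function fields, \emph{Ann. of Math.} 129 (1989).

\bibitem[Rou16]{Rou} E. Rousseau, Hyperbolicity, automorphic forms and Siegel modular varieties, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

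\bibitem[RT18]{RT} E. Rousseau and F. Touzet, Curves in Hilbert modular varieties, \emph{Asian J. Math.} 22 (2018).

\bibitem[Sch73]{Sch} W. Schmid, Variation of Hodge structure: the singularities of the period mapping, \emph{Invent. Math.} 22 (1973).

\bibitem[Tsu85]{Tsu85} S. Tsuyumine, On the Kodaira dimensions of Hilbert modular varieties, \emph{Invent. Math.} 80 (1985).

\bibitem[Tsu86]{Tsu86} S. Tsuyumine, Multitensors of differential forms on the Hilbert modular variety and on its subvarieties, \emph{Math. Ann.} 274 (1986).

\bibitem[VZ02]{VZ} E. Viehweg and K. Zuo, Base spaces of non-isotrivial families of smooth minimal models, in \emph{Complex geometry (G\"ottingen, 2000)}, Springer, 2002.

\bibitem[Zar85]{Zar} Yu. G. Zarhin, A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction, \emph{Invent. Math.} 79 (1985).

\bibitem[Zuo00]{Zuo} K. Zuo, On the negativity of kernels of Kodaira--Spencer maps on Hodge bundles and applications, \emph{Asian J. Math.} 4 (2000).

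\end{thebibliography}

\end{document}
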